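\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\unif}{\mathfrak{u}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\KL}{KL}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\dist}{\langle}{\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

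\title[Cutoff and its failure for the Chung--Diaconis--Graham process]{Cutoff and its failure for the Chung--Diaconis--Graham process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Markov chain $x\mapsto ax+b$ modulo $q$ has a cutoff along
every sequence of moduli if and only if the associated self-similar measure is
absolutely continuous. For the original process of Chung, Diaconis and Graham,
cutoff fails even along a sequence of primes. We also prove that cutoff can
fail only if a fraction with denominator $q$ has very few digit changes.
\end{abstract}

\maketitle

\section{Statement of results}

Let $q$ be a large odd integer. The walk $x\mapsto x+b$ on $\Z/q\Z$, with
independent steps $b$ uniform in $\{-1,0,1\}$, needs about $q^2$ steps to
equidistribute. Chung, Diaconis and Graham~\cite{CDG} discovered that a
deterministic doubling speeds this up enormously: the chain $x\mapsto 2x+b$
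always mixes in $O(\log q\log\log q)$ steps. Its mixing time depends on the
arithmetic of $q$. It has order $\log q\log\log q$ for $q=2^L-1$
(see~\cite{CDG,Hil06}), and order $\log q$ for typical $q$. In the typical
case, Eberhard and Varj\'u~\cite{EV} showed that the distance to equilibrium
falls abruptly from $1$ to $0$. This is the cutoff phenomenon~\cite{Dia}.

Their theorem leaves open whether cutoff holds for all moduli, or at least for
all primes, at a time depending on $q$. In this paper, we answer both questions
negatively. We also determine, for every multiplier and every finitely
supported step distribution, whether cutoff holds for all moduli, and we
describe the obstruction to it.

\medskip

Here is the general setting. Fix an integer $a\geq2$ and a finitely supported
probability measure $\mu$ on $\Z$ whose support has differences generating
$\Z$. Let $(b_j)$ be independent with law $\mu$. The chain $x\mapsto ax+b$
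started from $0$ is distributed at time $n$ as
\[
X_n=\sum_{0\leq j<n}a^jb_j .
\]
A \emph{modulus} is an integer $q\geq2$ coprime to $a$. Let $\mu_n$ be the law
of $X_n$ modulo $q$, let $\unif$ be the uniform law on $\Z/q\Z$, and set
\[
d_q(n)=\norm{\mu_n-\unif},\qquad t_q(\epsilon)=\min\{n: d_q(n)\leq\epsilon\},
\]
where $\norm{\cdot}$ is the total variation norm (half the $\ell^1$ norm).
The function $d_q$ is nonincreasing, and any other starting point gives the
same function. There is \emph{cutoff} along a sequence of moduli if
$t_q(\epsilon)/t_q(1-\epsilon)\to1$ for all $\epsilon\in(0,1/2)$. By the
\emph{classical case}, we mean $a=2$ and $\mu$ uniform on $\{-1,0,1\}$.

Typical moduli are governed by the Shannon entropy $H(X_n)$ of the integer
$X_n$, through the number $\alpha=\lim n\log a/H(X_n)\in[1,\infty)$.

\begin{thm}[\cite{EV}]\label{thm:EV}
Let $\delta>0$. If $n\leq(\alpha-\delta)\log_aq$, then $d_q(n)\to1$ as
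$q\to\infty$. If $\alpha<2$ and $n\geq(\alpha+\delta)\log_aq$, then
$d_q(n)=o(1)$ for a proportion $1-o(1)$ of the moduli, and of the prime moduli.
\end{thm}

In the classical case $\alpha=1.01136\ldots$; earlier bounds for this constant
are in~\cite{CDG,Hil09}. Our first result shows that the exceptional primes
can have a different kind of behaviour, and not just a different mixing time.

\begin{thm}\label{thm:primes}
Consider the classical case. There exist $\sigma,C>0$ and infinitely many
integers $L$ for which at least $2^{3L/5}/(CL)$ primes $q\in[2^{L-1},2^L]$
satisfy
\[
\frac1{500}\leq d_q(n)\leq\frac14\qquad\text{whenever}\quad
\Bigl(\frac75-\sigma\Bigr)L\leq n\leq\Bigl(\frac75-\frac\sigma2\Bigr)L .
\]
In particular, there is no cutoff along the primes.
\end{thm}

For general $a$ and $\mu$, the relevant object is the law $\nu$ of
$Y=\sum_{j\geq1}a^{-j}b_j$ on $\T=\R/\Z$. As an image of a Bernoulli measure,
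it is invariant and ergodic under $x\mapsto ax$. Hence, it is either Lebesgue
measure or singular. In the classical case it is singular, since its first
Fourier coefficient $\prod_{j\geq1}(1+2\cos(2\pi2^{-j}))/3$ is nonzero.

\begin{thm}\label{thm:dichotomy}
Cutoff holds along every sequence of moduli tending to infinity if and only if
$\nu$ is Lebesgue measure. More precisely:
\begin{itemize}
\item if $\nu$ is Lebesgue measure, then $t_q(\epsilon)=\log_aq+O_\epsilon(1)$
for all moduli $q$;
\item if $\nu$ is singular, there are an integer $R$ and a sequence of moduli
$q=a^L-c$, with $L\to\infty$ and $1\leq c\leq L^{O(1)}$, along which
\[
\frac{1-\theta}{32}-o(1)\leq d_q\bigl(\lfloor(R+\theta)L\rfloor\bigr)
\leq\frac18+o(1)\qquad\text{for every }\theta\in(0,1).
\]
\end{itemize}
In the classical case, one can take $R=3$.
\end{thm}

The mechanism is easy to describe. If $q=a^L-c$, then $X_{RL}/q$ is very close
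to $V=Y_0+cY_1+\dotsb+c^{R-1}Y_{R-1}$, where the $Y_i$ are independent copies
of $Y$. For a suitable $c$, the law of $V$ is singular, but one needs a very
large number $M$ of its digits to detect this. Moreover, the detection becomes
possible gradually, not abruptly. At time $(R+\theta)L$, about $(1-\theta)L$
digits of $X_n/q$ are still those of $V$. Taking $L=M$, we obtain a distance
to equilibrium that stays away from $0$ and $1$ for a time of order $L$.

\medskip

In all these examples, the expansion of $1/q$ in base $a$ consists essentially
of a few long runs of zeros, up to the mixing time. Such a feature is
unavoidable. Write $\dist{x}$ for the distance from $x$ to $\Z$, and let
\[
\wt_q(n)=\min_{0<\xi<q}\ \sum_{0\leq j<n}\dist{a^j\xi/q}^2 .
\]
The sum measures how often the digits of $\xi/q$ depart from a run of $0$'s or
of $(a-1)$'s.

\begin{thm}\label{thm:criterion}
For all $\kappa,\epsilon\in(0,1/2)$, there exist $C,\gamma>0$ such that, for
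all moduli $q$ and all $n\geq1$,
\[
d_q(n)\leq1-\epsilon\quad\text{and}\quad\wt_q(n)\geq\kappa n
\qquad\Longrightarrow\qquad d_q\bigl(n+\lceil Cn^{1-\gamma}\rceil\bigr)\leq\epsilon .
\]
\end{thm}

This criterion applies to an individual modulus, and requires no knowledge of
its mixing time. It implies that counterexamples are rare.

\begin{cor}\label{cor:rare}
For every $\delta>0$, cutoff holds along the prime moduli outside a set having
$O(Q^{\max(2-\alpha,0)+\delta})$ elements up to $Q$.
\end{cor}

\begin{proof}
We may assume $\delta<1$. Let $n_q=\lfloor(\alpha-\delta/2)\log_aq\rfloor$,
and call a prime exceptional if $\wt_q(n_q)<\kappa n_q$, for a small $\kappa$
to be chosen. If $q$ is large and not exceptional, then $n=t_q(1-\epsilon)$ is
at least $n_q$ by Theorem~\ref{thm:EV}. As $\wt_q$ is nondecreasing and
superadditive, $\wt_q(n)\geq\kappa n/2$, and Theorem~\ref{thm:criterion} gives
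cutoff.

Let $q\in(Q/2,Q]$ be exceptional, and let $N=n_{\lceil Q/2\rceil}$. If
$\dist{a^jx}<a^{-2}$, the digits of $x$ of ranks $j+1$ and $j+2$ coincide.
Hence, some nonzero $\xi/q$ has at most $a^4\kappa n_q$ changes among its first
$N$ digits. For small $\kappa$, there are $O(Q^{\delta/2})$ such strings of
digits. Each of them defines an interval of length $a^{-N}$, which contains
$O(1+Q^{2-\alpha+\delta/2})$ fractions with denominator at most $Q$. The
fraction determines the prime $q$, and it remains to sum over dyadic $Q$.
\end{proof}

\begin{rmk}
For $\alpha<2$, the large sieve argument of~\cite{EV} already gives a power
saving for the number of exceptional primes. Theorem~\ref{thm:primes} shows
that, in the classical case, the exceptional set really has polynomial size.
For $\alpha\geq2$, the article~\cite{EV} only locates the mixing time within a
factor $2$, for most primes in a logarithmic sense.
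Corollary~\ref{cor:rare} gives cutoff in this range with $O(Q^\delta)$
exceptions. It does not identify the cutoff time, which is expected
in~\cite{EV} to be $\alpha\log_aq$ for typical $q$.
\end{rmk}

\begin{rmk}
Breuillard and Varj\'u~\cite{BV} study cutoff for a typical multiplier modulo a
prime, while our multiplier is fixed. Blachar, Hermon and Salez~\cite{BHS}
characterize cutoff for sparse random walks on abelian groups. Their theorem
concerns identically distributed increments, and does not apply to the
increments $a^jb_j$.
\end{rmk}

Our arguments combine Fourier analysis and entropy. The link between Fourier
coefficients and digit changes goes back to~\cite{CDG}. From~\cite{EV}, we
borrow the use of the large sieve and the variance bound of
Lemma~\ref{lem:variance}. The combination of such a bound with a Poincar\'e
inequality is the varentropy method of Salez~\cite{Sal}. Here, it is applied to
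a randomly thinned sum, as in the sprinkling arguments of percolation theory.
The basic tools are collected in Section~\ref{sec:prelim}. The integer $c$ is
constructed in Section~\ref{sec:scale}. Theorems~\ref{thm:dichotomy},
\ref{thm:primes} and~\ref{thm:criterion} are then proved in
Sections~\ref{sec:dichotomy}, \ref{sec:primes} and~\ref{sec:criterion}.

\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, constants (including those implied by $O$, $\ll$ and
$\asymp$) depend only on $a$ and $\mu$. We write $e(x)=e^{2\pi ix}$, and
$\tau_x$ for the translation by $x$. Convolution with a probability measure
does not increase total variation distances; we use this constantly to discard
independent summands.

\subsection{Fourier estimates}

Let $\hat\rho(x)=\sum_k\rho(k)e(kx)$. A signed measure $\rho$ on $\Z/q\Z$
satisfies
\begin{equation}\label{eq:parseval}
4\norm{\rho}^2\leq\sum_{\xi\bmod q}\abs{\hat\rho(\xi/q)}^2 .
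\end{equation}
The assumption on the support of $\mu$ gives $c_0>0$ such that
\begin{equation}\label{eq:gap}
\abs{\hat\mu(x)}^2\leq1-c_0\dist{x}^2 .
\end{equation}
The function $\hat\mu$ has finitely many zeros in $\T$. We fix $J\geq1$ such
that those in $\Z[1/a]$ all belong to $a^{-J}\Z$. Let
\[
F_N(x)=\abs{\E e(xX_N)}^2=\prod_{0\leq j<N}\abs{\hat\mu(a^jx)}^2,\qquad
\Lambda_p=\sup_x\sum_{0\leq k<a}\abs{\hat\mu(x+k/a)}^p .
\]
At most one of the points $x+k/a$ is at distance less than $1/(2a)$ from $\Z$,
so $\Lambda_p\to1$ as $p\to\infty$. Since
$F_N(x)=\abs{\hat\mu(x)}^2F_{N-1}(ax)$, an induction gives
\begin{equation}\label{eq:Lambda}
\sum_{0\leq k<a^N}F_N(x+ka^{-N})^{p/2}\leq\Lambda_p^N .
\end{equation}
In the classical case,
$\abs{\hat\mu(x)}^2+\abs{\hat\mu(x+1/2)}^2=(2+8\cos^2 2\pi x)/9$, whence
$\Lambda_2=10/9<2^{1/6}$.

We need the large sieve inequality~\cite{MV} in the following form, obtained
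from the usual one by splitting the points into separated families.

\begin{lem}\label{lem:sieve}
Let $P$ be a trigonometric polynomial with frequencies $O(a^N)$. If a finite
family $(x_i)$ has at most $T$ members in each arc of length $a^{-N}$, then
$\sum\abs{P(x_i)}^2\ll Ta^N\int_\T\abs{P}^2$.
\end{lem}

Integrating~\eqref{eq:Lambda}, we deduce that in the classical case
\begin{equation}\label{eq:sieve}
\sum_iF_N(x_i)\ll T\,2^{N/6}.
\end{equation}

\subsection{Entropy}

The next lemma turns a small gain of entropy into approximate invariance under
a translation.

\begin{lem}\label{lem:gain}
Let $\rho$ be a finitely supported probability measure on $\Z$ or $\Z/q\Z$, and
let $\rho'$ be its convolution with the law of $a^jb_j$. Then
\[
\norm{\rho'-\tau_{a^j}\rho'}^2\leq
\norm[\big]{\sqrt{\rho'}-\tau_{a^j}\sqrt{\rho'}}_{\ell^2}^2\ll H(\rho')-H(\rho).
\]
\end{lem}

\begin{proof}
The first inequality is Cauchy--Schwarz. Next,
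\[
\Delta:=H(\rho')-H(\rho)=\sum_b\mu(b)\KL(\tau_{ba^j}\rho\,|\,\rho'),
\]
and the relative entropy $\KL(\rho_1|\rho_2)$ is at least
$\norm{\sqrt{\rho_1}-\sqrt{\rho_2}}_{\ell^2}^2$. Hence, for all $b$ in the
support of $\mu$, the function $\tau_{-ba^j}\sqrt{\rho'}$ is within
$O(\sqrt\Delta)$ of $\sqrt\rho$. Translation by $(b-b')a^j$ therefore moves
$\sqrt{\rho'}$ by $O(\sqrt\Delta)$, and $1$ is a sum of boundedly many
differences $b-b'$.
\end{proof}

For a finite set $A$ of indices, let $\mu_A$ be the law of
$X_A=\sum_{j\in A}a^jb_j$ modulo $q$. Set
\[
d(A)=\norm{\mu_A-\unif},\qquad D(A)=\log q-H(\mu_A).
\]
Both are nonincreasing in $A$, and invariant under translation of $A$ since $a$
is invertible modulo $q$. For $j\notin A$, the gain $D(A)-D(A\cup\{j\})$ is the
mutual information between $b_j$ and $X_{A\cup\{j\}}$. It is thus at most
$H(\mu)$, and it is nonincreasing in $A$ by the data processing inequality.

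\begin{lem}\label{lem:variance}
If $d(A)\leq1-\epsilon$, then $D(A)\leq C_\epsilon\sqrt{\abs A+1}$.
\end{lem}

\begin{proof}
We follow~\cite[Section~2]{EV}. The variable $\iota_A=\log(q\mu_A(X_A))$ has
mean $D(A)$. For $j\in A$, the difference $\iota_A-\iota_{A\setminus\{j\}}$ is
at least $\log\mu(b_j)$, and the expectation of its exponential is at most
$\sum_b\mu(b)\sum_x\mu_A(x+ba^j)=1$. Its second moment is therefore bounded. As
$\iota_{A\setminus\{j\}}$ does not depend on $b_j$, the Efron--Stein
inequality~\cite[Theorem~3.1]{BLM} shows that $\iota_A$ has variance
$O(\abs A)$. Finally, $1-d(A)=\E\min(1,e^{-\iota_A})$, so that
$\Pbb(\iota_A\leq\log(2/\epsilon))\geq\epsilon/2$. Chebyshev's inequality
concludes the proof.
\end{proof}

\subsection{Smoothing}

Let $K_m$ be the uniform law on $[0,a^{-m}]\subset\T$, and let $U_m$ be the
uniform law on $\{0,\dotsc,\lceil qa^{-m}\rceil-1\}\subset\Z/q\Z$.

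\begin{lem}\label{lem:smooth}
Let $X\in\Z/q\Z$ and $V\in\T$ be random variables with laws $\rho$ and $\eta$,
such that $\dist{X/q-V}\leq t$. Then
\[
\abs[\big]{\,\norm{\rho*U_m-\unif}-\norm{\eta*K_m-\Leb}\,}\leq a^m(t+1/q).
\]
\end{lem}

\begin{proof}
Let $T=\lceil qa^{-m}\rceil$. Spreading each residue $x$ uniformly on
$[x/q,(x+1)/q]$, we see that $\norm{\rho*U_m-\unif}$ is the distance to $\Leb$
of the law of $X/q$ convolved with the uniform law on $[0,T/q]$. This uniform
law is within $a^m/q$ of $K_m$. Moreover,
$\norm{\tau_xK_m-K_m}\leq a^m\dist{x}$.
\end{proof}

\section{Slowly detected singularity}\label{sec:scale}

Throughout this section, $\nu$ is singular. Fix an odd integer $R\geq3$ with
$\Lambda_{R-1}^2<2$; in the classical case, we take $R=3$. Let $b_{i,j}$ be
independent with law $\mu$. For a positive integer $c$, let $\eta$ be the law
on $\T$ of
\[
V=\sum_{0\leq i<R}c^iY_i,\qquad Y_i=\sum_{j\geq1}a^{-j}b_{i,j},
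\]
and let $h(m)=\norm{\eta*K_m-\Leb}$. This is a nondecreasing function of $m$,
as $K_m$ is an average of translates of $K_{m+1}$.

\begin{prop}\label{prop:scale}
There exists $\gamma>0$ such that, for every large $\ell$, one can find a
positive integer $c<a^\ell$ with $c\equiv1\pmod a$, and an integer
$M\geq e^{\gamma\ell}$, with the following properties.
\begin{enumerate}
\item Let $W=\ell^4$. For some $j_0\in[0,W)$, translation by $a^{j_0}$ moves the
law of the integer $Z=\sum_{0\leq i<R}c^i\sum_{0\leq j<W}a^jb_{i,j}$ by
$O(\ell^{-3/2})$ in total variation.
\item As $\ell\to\infty$, uniformly in $1\leq m\leq M$,
\[
\frac{m}{16M}-o(1)\leq h(m)\leq\frac18 .
\]
\end{enumerate}
\end{prop}

We choose $c$ by averaging, as in Marstrand's projection theorem or in
universal hashing. Let $\lambda_k$ be the law modulo $a^k$ of
$\sum_{0\leq i<R-1}c^i\sum_{0\leq j<k}a^jb_{i,j}$, and let $\bar\lambda_k$ be
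the average of its translates by the multiples of $a^{k-1}$. Note that one of
the $R$ layers is kept in reserve.

\begin{lem}\label{lem:hash}
There exists $\gamma>0$ such that, for every large $\ell$, some positive
$c<a^\ell$ with $c\equiv1\pmod{a^J}$ satisfies
$\norm{\lambda_k-\bar\lambda_k}\leq e^{-2\gamma\ell}$ for all $k\geq\ell$.
\end{lem}

\begin{proof}
Discarding the variables with $j<k-\ell$, we reduce to $k=\ell$. Let
$f(\xi)=F_\ell(\xi a^{-\ell})$ and $p=(R-1)/2$. Multiplication by $c$ permutes
the residues modulo $a^\ell$ that are not multiples of $a$. Grouping the
factors in $p$ pairs and applying H\"older's inequality, we get
from~\eqref{eq:parseval}
\[
4\norm{\lambda_\ell-\bar\lambda_\ell}^2
\leq\sum_{a\nmid\xi}\ \prod_{0\leq i<R-1}f(c^i\xi)
\leq\sum_{a\nmid\xi}f(\xi)^pf(c\xi)^p .
\]
Take $c=1+ta^J$ with $t$ uniform in $[0,a^{\ell-J})$. If $a\nmid\xi$, some
prime divides $\xi$ to a lower power than it divides $a$, so the order of $\xi$
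modulo $a^{\ell-J}$ is at least $2^{\ell-J}$. Hence, $c\xi$ takes each value
with probability at most $2^{J-\ell}$. By~\eqref{eq:Lambda}, the mean of the
last sum is at most $2^{J-\ell}\Lambda_{R-1}^{2\ell}$, which is exponentially
small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:scale}]
Let $c$ be given by Lemma~\ref{lem:hash}. We start with the first property.
Since $\lambda_k\leq a\bar\lambda_k$, we have for $k\geq\ell$
\[
H(\lambda_{k-1})+\log a-H(\lambda_k)=\KL(\lambda_k|\bar\lambda_k)
\leq a\norm{\lambda_k-\bar\lambda_k}\leq ae^{-2\gamma\ell}.
\]
Summing over $k$ gives $H(\lambda_W)\geq W\log a-O(\ell)$. The terms of $Z$
with $i\geq1$ add up to $c$ times an integer whose law modulo $a^W$ is
$\lambda_W$. Their sum has therefore entropy at least $W\log a-O(\ell)$. Now
add the $W$ terms $a^jb_{0,j}$ one at a time. As $\abs Z\ll a^{W+R\ell}$, the
entropy increases by $O(\ell)$ in total, so one of the terms increases it by
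$O(\ell/W)$. Lemma~\ref{lem:gain} gives~(1).

For any $s\geq1$, the variable $V$ is distributed modulo $1$ as the sum of
$a^{-s-j_0}Z$ and an independent variable. (The terms of $a^{-s-j_0}Z$ that do
not appear in $V$ are integers.) Thus,
\begin{equation}\label{eq:seam}
\norm{\eta-\tau_{a^{-s}}\eta}\ll\ell^{-3/2}\qquad\text{for all }s\geq1 .
\end{equation}

Next, we show that $\eta$ is singular. It is invariant and ergodic under
$x\mapsto ax$, so it suffices to find a nontrivial Fourier coefficient that
does not vanish. Take $\xi\neq0$ with
$\hat\nu(\xi)=\prod_{j\geq1}\hat\mu(\xi a^{-j})\neq0$. If $c^i\xi a^{-j}$ were
a zero of $\hat\mu$, it would belong to $a^{-J}\Z$. So would $\xi a^{-j}$, and
these two numbers would be equal modulo $1$ as $c\equiv1\pmod{a^J}$. This is
impossible. Hence, $\hat\eta(\xi)=\prod_i\hat\nu(c^i\xi)\neq0$. By Lebesgue's
differentiation theorem, it follows that $h(m)\to1$. Let $M$ be the largest
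integer with $h(M)\leq1/8$.

To control the growth of $h$, we compare it with a subadditive function. Let
$\Gamma_m$ be the uniform law on the subgroup $a^{-m}\Z/\Z$, and let
$g(m)=\norm{\eta-\eta*\Gamma_m}$. The map $x\mapsto a^mx$ acts isometrically on
the measures invariant under this subgroup. It sends $\eta*\Gamma_m$ to $\eta$,
and $\eta*\Gamma_{m+m'}$ to $\eta*\Gamma_{m'}$. Therefore,
\[
g(m+m')\leq g(m)+\norm{\eta*\Gamma_m-\eta*\Gamma_{m+m'}}=g(m)+g(m').
\]
We claim that, uniformly in $m$,
\begin{equation}\label{eq:gh}
h(m)\leq g(m)\leq h(m)+o(1).
\end{equation}
The first inequality holds because $\Gamma_m*K_m=\Leb$. For the second one, let
$N=R\ell$, and let $U$ be uniform on $a^{-m-N}\{0,\dotsc,a^N-1\}$. Each point
of this set is a sum of $O(\ell)$ numbers $a^{-s}$, so~\eqref{eq:seam} gives
$\norm{\eta-\eta*U}\ll\ell^{-1/2}$. Write $\eta=\eta'*\eta''$, where $\eta'$
collects the terms of $V$ with $j\leq m+N$. Then
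\[
g(m)\leq\norm{\eta'*U-\eta'*U*\Gamma_m}+o(1).
\]
Both measures on the right are carried by $a^{-m-N}\Z$, so convolving them with
$K_{m+N}$ does not change their distance. As $U*K_{m+N}=K_m$, this distance is
$\norm{\eta'*K_m-\Leb}$. It differs from $h(m)$ by $O(a^{-\ell})$, because
$\eta''$ is carried by points of size $O(a^{-m-\ell})$. This
proves~\eqref{eq:gh}.

Discarding summands, we have
$g(1)\leq\norm{\lambda_\ell-\bar\lambda_\ell}\leq e^{-2\gamma\ell}$. Hence,
$h(m)\leq me^{-2\gamma\ell}$, and $M\geq e^{\gamma\ell}$ for large $\ell$.
Finally, for $m\leq M$, the integer $k=\lceil(M+1)/m\rceil$ is at most $2M/m$,
and
\[
1/8<h(km)\leq g(km)\leq kg(m)\leq k\,(h(m)+o(1)).
\]
This gives the lower bound in~(2).
\end{proof}

\section{Arbitrary moduli}\label{sec:dichotomy}

This section contains the proof of Theorem~\ref{thm:dichotomy}.

\subsection{The singular case}

Take $c$ and $M$ from Proposition~\ref{prop:scale}, and set $L=M$ and
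$q=a^L-c$. This is a modulus, and $\ell\ll\log L$. Since $a^L\equiv c\pmod q$,
the indices in $[iL,(i+1)L)$ contribute
$c^i\sum_{0\leq j<L}a^jb_{iL+j}$ to $X_n$ modulo $q$. Using
$1/q=a^{-L}+O(ca^{-2L})$, we obtain a coupling in which
\begin{equation}\label{eq:wrap}
\dist{X_{RL+k}/q-V}\ll a^{R\ell+k-L}\qquad(0\leq k\leq L).
\end{equation}
Let $n=\lfloor(R+\theta)L\rfloor$. With $m=\lfloor(1-\theta)L/2\rfloor$,
Lemma~\ref{lem:smooth} and Proposition~\ref{prop:scale} give
\[
d_q(n)\geq\norm{\mu_n*U_m-\unif}\geq h(m)-o(1)\geq(1-\theta)/32-o(1).
\]

For the upper bound, take instead $m=L-(R+1)\ell$, and let $U$ be the image of
$U_m$ under multiplication by $a^W$. Since $n\geq RL+W$ for large $\ell$, the
variable $X_n$ is the sum of a copy of $a^WX_{RL}$ and an independent variable.
By~\eqref{eq:wrap} with $k=0$ and Lemma~\ref{lem:smooth},
\[
\norm{\mu_n*U-\unif}\leq\norm{\mu_{RL}*U_m-\unif}\leq h(m)+o(1)\leq1/8+o(1).
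\]
It remains to remove $U$. For $W\leq s\leq L-W$, the indices $iL+s-j_0+j$ with
$0\leq i<R$ and $0\leq j<W$ contribute a copy of $a^{s-j_0}Z$ to $X_n$ modulo
$q$. Hence, $\norm{\mu_n-\tau_{a^s}\mu_n}\ll\ell^{-3/2}$. Each point of the
support of $U$ is a sum of $O(\ell)$ powers $a^s$ with
$W\leq s<W+(R+1)\ell$. It follows that
$\norm{\mu_n-\mu_n*U}\ll\ell^{-1/2}$, as required.
\qed

\subsection{The absolutely continuous case}

Assume that $\nu=\Leb$. The variable $X_n$ takes $O(a^n)$ values, which gives
the lower bound on $t_q(\epsilon)$.

For the upper bound, let $P_j(x)=\E e(xX_j)$. We first check that $P_j$
vanishes on $a^{-j}\Z\setminus a^{-J}\Z$. Let $\xi a^{-j}$ be such a point.
As $\hat\nu(\xi)=0$, there is $i\geq1$ with $\hat\mu(\xi a^{-i})=0$. Then
$\xi a^{-i}\in a^{-J}\Z$, which forces $i<j$, so $\hat\mu(\xi a^{-i})$ is a
factor of $P_j(\xi a^{-j})$. Fourier inversion modulo $a^j$ now shows that the
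atoms of $X_j$ have mass at most $a^{J-j}$. Consequently,
\begin{equation}\label{eq:Pj}
\int_\T\abs{P_j}^2\ll a^{-j},\qquad\int_\T\abs{P_j'}^2\ll a^j .
\end{equation}

Let $L=\lceil\log_aq\rceil$ and $n=L+k^2$, with $k\geq J$. Split $[L,n)$ into
$k$ blocks of length $k$, and consider $x=\xi/q$ with $0<\xi<q$. If each block
contains an index $i$ with $\dist{a^ix}\geq1/(2a)$, then
$F_n(x)\leq e^{-c_1k}F_L(x)$ for some $c_1>0$, by~\eqref{eq:gap}. By
Lemma~\ref{lem:sieve} and~\eqref{eq:Pj}, these points contribute
$O(e^{-c_1k})$ to $\sum_xF_n(x)$.

Otherwise, some block $[j,j+k)$ contains no such index, and then
$\dist{a^jx}<a^{-k}$. Thus, $x$ is at distance less than $a^{-j-k}$ from a
point of $a^{-j}\Z$. This point is not in $a^{-J}\Z$, since the distance from
$x$ to this set is at least $a^{-J}/q$. It is therefore a zero of $P_j$, and
\[
F_n(x)\leq\abs{P_j(x)}^2\leq a^{-2j-2k}\abs{P_j'(x')}^2
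\]
for some $x'$ within $a^{-j}$ of $x$. For each block, these points contribute
$O(a^{-2k})$, again by Lemma~\ref{lem:sieve} and~\eqref{eq:Pj}. Finally,
\eqref{eq:parseval} gives $d_q(L+k^2)^2\ll e^{-c_1k}+ka^{-2k}$, uniformly in
$q$.
\qed

\section{Prime moduli}\label{sec:primes}

We now prove Theorem~\ref{thm:primes}, so we work in the classical case. The
moduli $2^L-c$ are too sparse for primes to be found among them. We use instead
a whole interval of moduli, by prescribing only the first $7L/5$ binary digits
of $1/q$. The other frequencies then have to be controlled by averaging over
$q$.

We need two facts on primes. By Huxley's theorem~\cite{Hux}, for fixed
$\vartheta>7/12$, the interval $[x,x+y]$ contains $(1+o(1))y/\log x$ primes
when $x^\vartheta\leq y\leq x$. By the Brun--Titchmarsh inequality~\cite{MV},
an interval of length $y>w$ contains at most $2y/(\varphi(w)\log(y/w))$ primes
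in a given invertible class modulo $w$.

\subsection{The construction}

Let $\sigma\leq1/320$ be a small absolute constant, with $1/\sigma$ a multiple
of $20$. It will be fixed after Lemma~\ref{lem:periodic}. Take $c$ and $M$ from
Proposition~\ref{prop:scale}, with $R=3$, and set
\[
S=2\lfloor M/14\rfloor,\quad L=S/\sigma,\quad G=L/10,\quad E=7L/5,\quad
\omega=2^{-L}\bigl(1+c\,2^{-G}+c^22^{-2G}\bigr).
\]
Note that $\ell\ll\log L$. Let $I$ be the set of integers $q$ with
$\abs{1/q-\omega}\leq2^{-E}$. It is an interval in $[2^{L-1},2^L]$ of
cardinality $\abs I\asymp2^{3L/5}$. It contains $\asymp\abs I/L$ primes, since
$3/5>7/12$.

Let $q\in I$ be prime, and let $6L/5\leq n\leq E$. We have
$X_n/q=X_n\omega+O(2^{n-E})$. For $i\in\{0,1,2\}$, the indices in
$[L+(i-1)G,L+iG)$ contribute $c^iY_i+O(c^22^{-G})$ to $X_n\omega$ modulo $1$,
where the $Y_i$ are independent copies of $Y$. Smaller indices contribute
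$O(2^{-G})$, and larger ones contribute integers. Hence,
\begin{equation}\label{eq:primeV}
\dist{X_n/q-V}\ll2^{2\ell-G}+2^{n-E}.
\end{equation}
Applying Lemma~\ref{lem:smooth} with $m=\lfloor S/4\rfloor\sim M/28$, we get
\[
d_q(E-S/2)\geq h(m)-o(1)\geq1/448-o(1).
\]
This is the lower bound in the theorem.

From now on, $n=E-S$ and $m=7S$, so that $m\leq\min(M,G/2)$. Let $U$ be the
image of $U_m$ under multiplication by $2^{2S}$. Since $n\geq6L/5+2S$, the
estimate~\eqref{eq:primeV} at time $6L/5$ gives
\[
\norm{\mu_n*U-\unif}\leq\norm{\mu_{6L/5}*U_m-\unif}\leq h(m)+o(1)\leq1/8+o(1).
\]
By~\eqref{eq:parseval}, the theorem follows if we show that
\begin{equation}\label{eq:goal}
\sum_{0<\xi<q}F_n(\xi/q)\,\abs{1-\hat U(\xi/q)}^2=o(1)
\end{equation}
for a proportion $1/2-o(1)$ of the primes in $I$.

For each $q$ and $\xi$, use Dirichlet's theorem to choose coprime integers
$u,v$ with $1\leq v\leq2^{3L/5}$ and $\abs{\xi/q-u/v}\leq2^{-3L/5}/v$. Let
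$r=v\xi-uq$. Then $0<\abs r\leq2^{2L/5}$, and
\begin{equation}\label{eq:theta}
\theta:=\frac\xi q=\frac uv+\frac r{qv}=\frac uv+\frac{(r+O(1))\,\omega}v .
\end{equation}
The triple $(u,v,r)$ determines $q$ modulo $v$. We say that $\xi$ has
\emph{type} $(x,y)$, where $x=\lfloor\log_2\abs r\rfloor$ and
$y=\lfloor\log_2v\rfloor$.

As $v\xi\equiv r\pmod q$, at most $2^{4S+1}$ frequencies have $\max(x,y)<2S$.
Consider those for which $v$ is a power of $2$. Then $2^{2S}\xi$ is congruent
to an integer of absolute value at most $2^{4S}$, so
$\abs{1-\hat U(\theta)}\ll2^{4S-m}=2^{-3S}$. Their contribution
to~\eqref{eq:goal} is $O(2^{-2S})$. We treat the remaining frequencies in the
next two paragraphs.

\subsection{The case $\max(x,y)\geq2S$}

\begin{lem}\label{lem:far}
Fix a type $(x,y)$ with $\max(x,y)\geq2S$. The sum of $F_n(\xi/q)$, over all
primes $q\in I$ and all $\xi$ of this type, is $O(\abs I\,2^{-S/3})$.
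\end{lem}

\begin{proof}
We have $\abs{\theta-u/v}\leq2^{-2y}$, while distinct fractions with
denominators less than $2^{y+1}$ are $2^{-2y-2}$-separated.

Assume first that $y\geq L/4$. We count the pairs $(q,\xi)$ for which $\theta$
lies in a given arc of length $2^{-n}\leq2^{-2y}$. There are $O(1)$ choices for
$(u,v)$, then $O(1+2^{L+y-n})$ choices for $r$ by~\eqref{eq:theta}, and then
$O(\abs I2^{-y})$ choices for $q$. The number of pairs is thus
$O(\abs I(2^{-y}+2^{L-n}))=O(\abs I2^{-L/4})$. By~\eqref{eq:sieve}, the sum is
\[
\ll\abs I\,2^{-L/4+n/6}\leq\abs I\,2^{-L/60}\leq\abs I\,2^{-S/3}.
\]

Assume now that $y<L/4$, and let $z=\max(x-y-S,0)$. The ranges $[0,2y)$,
$[L+y-x,L+y)$ and $[E+y-x,E+y-x+z)$ are disjoint and contained in $[0,n)$,
because $x\leq2L/5$. Therefore,
\[
F_n(\theta)\leq F_{2y}(\theta)\,F_x(2^{L+y-x}\theta)\,F_z(2^{E+y-x}\theta).
\]
We sum the three factors in turn, from right to left.

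Fix $(u,v,r)$. As $q$ runs through its class modulo $v$ in $I$, the points
$2^{E+y-x}\theta$ stay in an interval of bounded length, with consecutive gaps
$\asymp2^y/\abs I$. Since $y+z\leq2L/5$, an arc of length $2^{-z}$ contains
$O(\abs I2^{-y-z})$ of them. By~\eqref{eq:sieve}, the sum of the third factor
over $q$ is $O(\abs I2^{-y-5z/6})$.

Fix $(u,v)$, and choose for each $r$ the prime $q$ maximizing the second
factor. By~\eqref{eq:theta}, the resulting points $2^{L+y-x}\theta$ have $O(1)$
members in each arc of length $2^{-x}$. The sum of these maxima over $r$ is
$O(2^{x/6})$.

Last, choose for each $(u,v)$ the pair $(r,q)$ maximizing the first factor. The
resulting points $\theta$ have $O(1)$ members in each arc of length $2^{-2y}$.
The sum of these maxima is $O(2^{y/3})$.

Altogether, the sum is $O(\abs I2^{t})$, where, using $x\leq y+S+z$,
\[
t=-\frac{2y}3+\frac x6-\frac{5z}6\leq\frac S6-\frac{y+z}2 .
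\]
The assumption $\max(x,y)\geq2S$ implies $y+z\geq S$, so $t\leq-S/3$.
\end{proof}

There are $O(L^2)$ types and $\asymp\abs I/L$ primes. By Markov's inequality,
the frequencies with $\max(x,y)\geq2S$ contribute $o(1)$ to~\eqref{eq:goal} for
a proportion $1-o(1)$ of the primes.

\subsection{The case where $v$ is small and has an odd prime factor}

For these frequencies, the digits of $\theta$ are periodic on two long
stretches. We show that, for most $q$, one of the stretches contains many
digit changes.

\begin{lem}\label{lem:periodic}
There is a constant $\delta\in(0,1)$, independent of $\sigma$, such that the
following holds for large $\ell$ and at least half of the primes $q\in I$. If
$\max(x,y)<2S$ and $v$ is not a power of $2$, then
$F_n(\xi/q)\leq2^{-\delta L/80}$.
\end{lem}

\begin{proof}
Let $w\in[2^s,2^{s+1})$ be odd, with $s\geq1$, and let $k=2s+2$. Say that $t/w$
is \emph{sparse} if $\dist{2^jt/w}>1/4$ for at most $\delta k$ indices
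$j\in[0,k)$. Say that $q$ is \emph{bad} if there are an odd $w\in[3,2^{2S})$
and $t$ coprime to $w$ such that $t/w$ and $(2^L-q)t/w$ are both sparse.

The inequality $\dist{2^jt/w}>1/4$ means that the binary digits of ranks $j+1$
and $j+2$ differ. For small $\delta$, the first $k+1$ digits of a sparse
fraction therefore take at most $2^{k/8+1}$ values. These digits determine the
fraction modulo $1$, among those with denominator less than $2^{s+1}$. For
given $s$, there are thus $O(2^{s/2})$ pairs of sparse fractions. A pair
$(t/w,(2^L-q)t/w)$ determines $w$, and $q$ modulo $w$. By the Brun--Titchmarsh
inequality, it accounts for a proportion $O(1/\varphi(w))=O(s2^{-s})$ of the
primes in $I$. Moreover, if $t$ is coprime to $w$, then $\dist{2^jt/w}>1/4$ for
some $j\leq s$, so $t/w$ can only be sparse if $\delta k\geq1$. The proportion
of bad primes is therefore
\[
\ll\sum_{2s+2\geq1/\delta}s\,2^{-s/2},
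\]
with an absolute constant. We fix $\delta$ so that this proportion is at most
$1/2$.

Assume that $q$ is not bad, and write $v=2^iw$ with $w\geq3$ odd. For
$2S\leq j<L/20$, the integer $t_j=2^{j-i}u$ is coprime to $w$. We use
$2^L/q=1+O(2^{\ell-G})$ and $r\equiv-uq\pmod w$ in~\eqref{eq:theta}. This
gives, modulo $1$ and uniformly in $j$,
\[
2^j\theta=\frac{t_j}w+o(1),\qquad
2^{j+L}\theta=\frac{(2^L-q)\,t_j}w+o(1).
\]
As $k\leq4S\leq L/80$, the range $[2S,L/20)$ contains disjoint blocks of length
$k$, of total length at least $L/80$. At the first index of each block, one of
the two fractions above is not sparse. Hence, $\dist{2^j\theta}\geq1/5$ for at
least $\delta L/80$ indices $j<n$. For such an index,
$\abs{\hat\mu(2^j\theta)}^2\leq1/2$.
\end{proof}

We now fix $\sigma<\delta/320$. The frequencies in Lemma~\ref{lem:periodic}
then contribute $O(2^{4S-\delta L/80})=o(1)$ to~\eqref{eq:goal}, for at least
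half of the primes. This proves~\eqref{eq:goal}, and Theorem~\ref{thm:primes}.
\qed

\section{The criterion for cutoff}\label{sec:criterion}

In this last section, we prove Theorem~\ref{thm:criterion}. Constants may now
depend on $\kappa$ and $\epsilon$ too. Assume that $d_q(n)\leq1-\epsilon$ and
$\wt_q(n)\geq\kappa n$. Since $X_n$ takes $O(a^n)$ values, we have
$\log q\ll n$. In particular, bounded values of $n$ give finitely many cases,
and we may assume that $n$ is large.

A direct Poincar\'e inequality for a few additional steps is not available,
because these steps leave some frequencies almost untouched. We use instead a
second parameter. Let $A_{m,p}$ be the random subset of $[0,m)$ obtained by
deleting each index independently with probability $p$, and let
\[
\Phi_m(p)=\E D(A_{m,p}).
\]
We will play the growth of $\Phi$ in $p$ against its convexity in $m$.

First, deleting an index changes $D$ by at most $H(\mu)$. With
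Lemma~\ref{lem:variance}, this gives
\begin{equation}\label{eq:Phin}
\Phi_n(p)\ll\sqrt n+pn .
\end{equation}
Second, $\Phi_m(p)-\Phi_{m+1}(p)=(1-p)\,\E[D(A)-D(A\cup\{0\})]$, where $A$ is
the translate of $A_{m,p}$ by $1$. This gain is nonnegative and decreases when
$A$ grows. Hence, $m\mapsto\Phi_m(p)$ is nonincreasing and convex.

Third, let $B$ be a large integer and let $p\leq1/2$. By~\eqref{eq:gap}, and
since $\wt_q(Bn)\geq B\kappa n$,
\[
\E\sum_{0<\xi<q}\abs{\hat\mu_{A_{Bn,p}}(\xi/q)}^2
=\sum_{0<\xi<q}\ \prod_{0\leq j<Bn}\bigl(p+(1-p)\abs{\hat\mu(a^j\xi/q)}^2\bigr)
\leq qe^{-c_0B\kappa n/2}.
\]
We fix $B$ so that the right-hand side is at most $\epsilon^2$. The sum on the
left is a $\chi^2$ distance, which dominates both $D$ and $d^2$. Therefore,
\begin{equation}\label{eq:PhiB}
\Phi_{Bn}(p)\leq1\quad\text{for }p\leq1/2,\qquad d_q(Bn)\leq\epsilon .
\end{equation}

Say that $(m,p)$ is \emph{unmixed} if
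$\Pbb(d(A_{m,p})\geq\epsilon)\geq1/2$. This property persists when $p$
increases.

\begin{lem}\label{lem:unmixed}
There are $K,c_2,p_*>0$ such that the following holds for $n\leq m\leq Bn$.
\begin{enumerate}
\item If $\Phi_m(p)\geq K\sqrt n$, then $(m,p)$ is unmixed.
\item If $(m,p)$ is unmixed and $2p\leq p_*$, then $\Phi_m(2p)\geq c_2pn$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Efron--Stein inequality, $D(A_{m,p})$ has variance $O(m)$. Under the
assumption of~(1), it exceeds $(K-O(1))\sqrt n$ with probability at least
$1/2$. For large $K$, Lemma~\ref{lem:variance} then gives $d(A_{m,p})\geq1/2$.

For~(2), consider $A\subset[0,m)$ with at most $\kappa n/2$ deleted indices.
Let $f=\sqrt{\mu_A}$, and let $f_\xi$ be its coefficients in the orthonormal
Fourier basis. By Lemma~\ref{lem:gain} and Parseval's identity,
\begin{align*}
\sum_{j\in A}\bigl[D(A\setminus\{j\})-D(A)\bigr]
&\gg\sum_{j\in A}\norm{f-\tau_{a^j}f}_{\ell^2}^2
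=\sum_\xi\abs{f_\xi}^2\sum_{j\in A}\abs{1-e(a^j\xi/q)}^2\\
&\geq\frac{\kappa n}2\,(1-f_0^2)\geq\frac{\kappa n}2\,d(A)^2 .
\end{align*}
The last step is the usual comparison between total variation and the Hellinger
affinity $f_0=\sum_x\sqrt{\mu_A(x)\unif(x)}$. Let $p_*=\kappa/(8B)$. For
$p'\in[p,2p]$, Markov's inequality shows that more than $\kappa n/2$ indices
are deleted with probability at most $1/4$. With probability at least $1/4$,
the set $A=A_{m,p'}$ therefore satisfies both the above estimate and
$d(A)\geq\epsilon$. Russo's formula gives
\[
\Phi_m'(p')=\sum_{0\leq j<m}\E\bigl[D(A\setminus\{j\})-D(A\cup\{j\})\bigr]\gg n,
\]
and we integrate over $[p,2p]$.
\end{proof}

Let $p_i=2^{i+1}K/(c_2\sqrt n)$. Suppose that $(m,p_i)$ is unmixed, with
$n<m\leq Bn$ and $p_{i+1}\leq p_*$. By Lemma~\ref{lem:unmixed}
and~\eqref{eq:Phin},
\[
\Phi_m(p_{i+1})\geq c_2p_in,\qquad\Phi_n(p_{i+1})\leq C_2p_in
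\]
for some constant $C_2$. Let $\beta=c_2/(2C_2)$ and
$m'=m+\lfloor\beta(m-n)\rfloor$. By convexity,
\[
\Phi_{m'}(p_{i+1})\geq\Phi_m(p_{i+1})-\frac{m'-m}{m-n}\,\Phi_n(p_{i+1})
\geq\frac{c_2p_in}2\geq K\sqrt n .
\]
Then $m'<Bn$ by~\eqref{eq:PhiB}, and $(m',p_{i+1})$ is unmixed by
Lemma~\ref{lem:unmixed}. Moreover, if $m-n\geq2/\beta$, then
$m'-n\geq(1+\beta/2)(m-n)$.

Now assume that $d_q(n+k)>\epsilon$ for some $k\geq2/\beta$. Then $n+k<Bn$
by~\eqref{eq:PhiB}, and $(n+k,p_0)$ is unmixed since deleting indices increases
$d$. The above step can be repeated as long as $p_{i+1}\leq p_*$, that is,
$\frac12\log_2n-O(1)$ times. We obtain
\[
k\,(1+\beta/2)^{\frac12\log_2n-O(1)}\leq Bn .
\]
Thus $k\ll n^{1-\gamma}$, with $\gamma=\frac12\min(1,\log_2(1+\beta/2))$. This
concludes the proof.
\qed

\end{document}
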